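\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Nn{\mathbb N}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\BB{\mathbb B}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cD{\mathcal D}
\def\cK{\mathcal K}
\def\eps{\varepsilon}
\def\dd{\mathfrak d}
\def\bb{\mathbf b}
\def\mm{\mathbf m}
\def\p{\partial}
\def\lla{\langle\!\langle}
\def\rra{\rangle\!\rangle}

\title[Dissipation scale in NLS]{On the dissipation scale in the damped/driven nonlinear Schr\"odinger equation in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation
\[
u_t-\nu\Delta u+i|u|^2u=\sqrt\nu\,\eta(t,x),\quad x\in K^n,\quad u|_{\p K^n}=0,
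\]
in a cube of dimension $n\le3$. The random force is smooth in $x$, white in $t$, and excites two given low modes. We find the exact exponents of all Sobolev norms of solutions as $\nu\to0$. For any initial data and any $m\ge0$, after a transient period the average of $\|u\|_m^2$ in time and ensemble equals $\nu^{(1-m)/2+o(1)}$. The same holds for every stationary measure. So the energy vanishes as $\nu^{1/2+o(1)}$, and it is dissipated at the space-scale $\nu^{1/4+o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the limit $\nu\to0$ for the damped/driven nonlinear Schr\"odinger equation
\begin{equation}\label{eq}
u_t-\nu\Delta u+i|u|^2u=\sqrt\nu\,\eta(t,x),\quad x\in K^n=[0,\pi]^n,\quad u|_{\p K^n}=0,
\end{equation}
where $n\le3$. We identify functions on $K^n$ with their odd $2\pi$-periodic extensions, and expand them as $u=\sum u_d\varphi_d$ in the orthonormal basis
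\[
\varphi_d(x)=(2/\pi)^{n/2}\sin(d_1x_1)\cdots\sin(d_nx_n),\qquad d\in\Nn^n .
\]
The Sobolev norms are $\|u\|_m^2=\sum|d|^{2m}|u_d|^2$. The force is $\eta=\p_t\xi$, where
\[
\xi(t,x)=\sum_d b_d\beta_d(t)\varphi_d(x).
\]
The real and imaginary parts of the $\beta_d$ are independent standard Brownian motions with respect to a filtration $\{\cF_t\}$. The real numbers $b_d$ do not depend on $\nu$ and satisfy
\begin{equation}\label{force}
B_k:=\sum_d|d|^{2k}b_d^2<\infty\quad\forall k,\qquad b_{(1,\dots,1)}\ne0,\quad b_{(2,1,\dots,1)}\ne0 .
\end{equation}
For example, $\eta$ may be a trigonometric polynomial in $x$.

Kuksin proposed eq.~\eqref{eq} as a model for two- and three-dimensional turbulence, see \cite{K99a,HK}. The viscosity and the force are those of the Navier--Stokes system, and the Hamiltonian flow $u_t+i|u|^2u=0$ plays the role of the Euler equation. By \cite{K99b,KN} the equation is globally well posed in the space $C_0(K^n)$ of continuous functions vanishing on the boundary.

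The main question about the model is how the norms of solutions scale with $\nu$. Let us write
\[
\lla f\rra=\nu\int_{t_0}^{t_0+1/\nu}\EE f(t)\,dt .
\]
Huang and Kuksin \cite{HK} proved that for smooth initial data, integer $m\ge3$ and any $\varkappa<1/35$,
\begin{equation}\label{old}
C^{-1}\nu^{1-2m\varkappa}\le\lla\|u\|_m^2\rra\le C\nu^{-m};
\end{equation}
the upper bound goes back to \cite{K99b}. This places the space-scale of solutions between $\nu^{1/2}$ and $\nu^{1/35}$. They also pointed out that it was not known whether the energy stays away from zero as $\nu\to0$. We have found no later improvement of \eqref{old} in the literature. Our main result determines all these exponents.

\begin{theorem}\label{main}
Let $n\le3$ and let \eqref{force} hold. For any $\delta,q>0$, integer $k\ge0$ and real $m\ge0$ there is $\nu_0>0$ with the following property. If $\nu\le\nu_0$, $u_0\in C_0(K^n)$ and
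\begin{equation}\label{t0}
t_0\ge\nu^{-1}\log^2\big(\nu^{-1}+|u_0|_\infty\big),
\end{equation}
then the solution of \eqref{eq} with $u(0)=u_0$ satisfies
\begin{enumerate}
\item
\[
\EE\sup_{t_0\le t\le t_0+1/\nu}|u(t)|_{C^k}^q\le\nu^{\frac{q(1-k)}4-\delta};
\]
\item
\[
\nu^{\frac{1-m}2+\delta}\le\lla\|u\|_m^2\rra\le\nu^{\frac{1-m}2-\delta}.
\]
\end{enumerate}
\end{theorem}

The theorem has two corollaries. Neither of them requires the equation to be mixing.

\begin{corollary}\label{c1}
As $\nu\to0$, any stationary measures $\mu_\nu$ of eq.~\eqref{eq} satisfy
\[
\int\|u\|_m^2\,\mu_\nu(du)=\nu^{\frac{1-m}2+o(1)},\qquad m\ge0 .
\]
In particular, their mean energy is $\nu^{1/2+o(1)}$, so it has no positive lower bound independent of $\nu$.
\end{corollary}

\begin{corollary}\label{c2}
Let $n=2$ or $3$, and let \eqref{t0} hold. Then $\lla\|u\|_1^2\rra\to B_0$. For each $\delta>0$, the modes with $|d|\notin[\nu^{-1/4+\delta},\nu^{-1/4-\delta}]$ contribute $O(\nu^\delta)$ to this quantity. Moreover, for every $q>0$, uniformly in $0<l\le1$,
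\[
\Big\langle\!\!\Big\langle\int_{S^{n-1}}\int_{[0,2\pi]^n}|u(x+le)-u(x)|^q\,dx\,de\Big\rangle\!\!\Big\rangle=\nu^{o(1)}\min(l,\nu^{1/4})^q .
\]
\end{corollary}

To compare with the Kolmogorov theory \cite{Fr}, one should make the force of order one. Put $\eps=\nu^{1/4}$ and $u(t,x)=\eps\,w(\eps^2t,x)$. With a new process $\xi$ of the same law,
\begin{equation}\label{weq}
dw=(\eps^2\Delta w-i|w|^2w)\,ds+d\xi .
\end{equation}
The viscosity is now $\eps^2$, and energy is dissipated at a mean rate which tends to $B_0$. Theorem~\ref{main} says that $|w|$ is nevertheless only $\eps^{-o(1)}$. This is the zeroth law of turbulence, up to a factor smaller than any power of the viscosity. It is much stronger than weak anomalous dissipation in the sense of \cite{BCPW}, which asks only that the energy be $o(\eps^{-2})$.

Exact exponents for all Sobolev norms are known for the stochastic Burgers equation \cite{Bor,BK}, where the energy is lost in shocks. Here the inviscid equation preserves smoothness, and the structure functions in Corollary~\ref{c2} are flat in the inertial range. In both respects \eqref{weq} is closer to a passive scalar in the Batchelor regime \cite{BBP}. For $\eta=0$, solutions of order one reach the scale $\nu^{1/3}$, see \cite{K99a,Bir}. This does not conflict with Theorem~\ref{main}, since the forced solutions become small.

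Everything follows from the upper bound on $|w|$. Suppose that $|w|$ is large in some region, while the dissipation there is of order one. Then in suitable units the phase $\phi$ of $w$ approximately solves
\begin{equation}\label{phase0}
(\p_t-\Delta)^2\phi=|\nabla\phi|^2+\phi\,\dot W(t),
\end{equation}
where $W$ is a scalar Brownian motion. The linear part of \eqref{phase0} is exponentially unstable. This is the shear-induced chaos known for a single oscillator \cite{LY,CE,Bax}. Instability alone is not enough, because it might saturate in a pattern which dissipates no more than the force supplies. We show that the noise drives any such pattern to blow-up. The probability of this is small, but the energy lost is far larger than its reciprocal.

The blow-up argument combines three ingredients. The first is a Harnack-type inequality for \eqref{phase0}, obtained by the test function method \cite{MP}. The second is that for $n\le3$ a large solution cannot invade a region where the solution is small. The third is that fast variations of $W$ realise the maps $f\mapsto|\nabla f|^2-2hf$, and that a bounded number of such maps creates a flat spot in any function which is not nearly affine. Generating nonlinear terms by large controls is an idea from geometric control theory \cite{AS,GHM}; the term $|\nabla f|^2$ is used in this way in \cite{DN}.

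We do not remove the factors $\nu^{\pm\delta}$. We also do not treat $n\ge4$, where the dissipation is no longer subcritical for \eqref{phase0}.

In Section~\ref{s2} we give the basic estimates and state a local lower bound for the dissipation, Theorem~\ref{local}. Section~\ref{s3} derives the phase equation, Section~\ref{s4} contains a priori estimates for it, and Section~\ref{s5} constructs the blow-up. Theorem~\ref{local} is proved in Section~\ref{s6}, and Theorem~\ref{main} and its corollaries in Section~\ref{s7}. Auxiliary facts are collected in two appendices.

Constants $C,c>0$ are independent of $\nu$. We write $\BB_r(x)$ for a ball, $\BB_r=\BB_r(0)$, and $\cH=\p_t-\Delta$. The supremum of $|F|$ over a set $\BB$ is $\|F\|_\BB$. For $e=(e^1,e^2)\in\R^2$ we put $e^\perp=(-e^2,e^1)$ and $e\wedge e'=e^\perp\cdot e'$. The standard basis of $\R^2$ is $e_1,e_2$.

\section{Solutions and estimates}\label{s2}

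By \cite{K99b,KN}, for each $u_0\in C_0(K^n)$ eq.~\eqref{eq} has a unique global strong solution. The solutions form a Markov process, and $\sup_{t\le T}|u(t)|_\infty$ has all moments; see also \cite[Section 2]{HK}. Subtracting the Wiener process from a solution, we see that it is a measurable function of the path of $\xi$ and is smooth in $x$ for positive times.

From now on we work with eq.~\eqref{weq}. Denote
\[
\sigma(x)^2=\sum_db_d^2\varphi_d(x)^2,\quad\dd(x)=\operatorname{dist}(x,\p K^n),\quad\cD_p=\eps^2\int_{K^n}|w|^p|\nabla w|^2dx .
\]
By \eqref{force}, $\sigma(x)\asymp\prod_j\sin x_j$ on $K^n$.

\begin{lemma}\label{basic}
For even $p\ge2$ and integer $k\ge0$,
\begin{gather}
\frac d{ds}\,\EE\int|w|^{p+2}dx+\EE\cD_p\le C_p\,\EE\int\sigma^2|w|^pdx,\label{Lp}\\
\eps^2\int|w|^{p+2}\dd^{-2}dx\le C_p\cD_p,\label{hardy}\\
\EE\sup_{[s+1,s+3]}\big(\eps^k|\nabla^kw|_\infty\big)^{\frac p{k+1}}\le C_{k,p}\,\eps^{-n}\Big(1+\EE\int|w(s)|^pdx\Big).\label{smooth}
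\end{gather}
\end{lemma}

\begin{proof}
The nonlinearity does not contribute to It\^o's formula for functions of $|w|$, and \eqref{Lp} follows. Estimate \eqref{hardy} is Hardy's inequality for $|w|^{1+p/2}$.

The function $F=(1+|w|^2)^{1/2}$ is convex in $w$. Hence
\[
F(s+t)\le e^{t\eps^2\Delta}F(s)+Ct+I(t),
\]
where $I$ is a stochastic convolution with a bounded integrand. By Kolmogorov's criterion, the supremum of $|I|$ over $t\le3$ and a cube of side $\eps$ has bounded moments. Summing over the cubes and using the $L^p$--$L^\infty$ bound for the heat semigroup, we get \eqref{smooth} for $k=0$, even on $[s+\frac12,s+3]$.

Let $A$ be the supremum of $1+|w|_\infty+|\xi-\xi(s)|_{C^{k+2}}$ on this interval. Measure time in units $A^{-2}$ and length in units $\eps/A$. Then $(w-\xi+\xi(s))/A$ is a bounded solution of a semilinear heat equation whose coefficients are bounded in $C^k_x$. Interior estimates give $\eps^k|\nabla^kw|\le C_kA^{k+1}$ on $[s+1,s+3]$.
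\end{proof}

To close \eqref{Lp} we need the dissipation to be much larger than $\sigma^2$ wherever $|w|$ is large. Fix $\delta,\cK>0$. Let $w(0)$ be smooth and non-random, let $x_0\in K^n$, and suppose that
\begin{equation}\label{range}
\eps^{-\delta}\le R:=|w(0,x_0)|\le\cK\sigma\dd/\eps,\qquad\sigma=\sigma(x_0),\quad\dd=\dd(x_0).
\end{equation}
We set
\[
\tau=(2R\sigma)^{-2/3},\qquad\kappa=\frac{\sigma\sqrt\tau}R=\frac1{2\tau R^2},\qquad v(t,x)=e^{it/2\kappa}\,\frac{w(\tau t,x_0+\eps\sqrt\tau x)}{w(0,x_0)} .
\]
Then $\kappa^{-2}|\nabla v|^2=\eps^2|\nabla w|^2/\sigma^2$. For small $\eps$, condition \eqref{range} implies
\begin{equation}\label{param}
\eps^2\le\kappa\le R^{-1},\quad c\eps^{2/3}\le\tau\le C\eps^{-2/3},\quad\eps\sqrt\tau\le\cK\kappa\dd,\quad\dd\ge c\eps .
\end{equation}
Let
\[
L=\log(1/\eps),\qquad X=\exp(L^{0.8}).
\]
Denote by $\mathcal G$ the family of cylinders $[0,T]\times\BB_r$, where $T$ is a power of two in $[1,2L^{10}]$, and $r$ is either such a power or equals $X$. It has $O(\log^2L)$ members.

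\begin{theorem}\label{local}
There is $\eps_0(\delta,\cK)>0$ with the following property. If $\eps\le\eps_0$, \eqref{range} holds and
\begin{equation}\label{lip}
\PP\Big\{\sup_{t\le2L^{10}}|\nabla v(t)|_\infty>\kappa^{-0.51}\Big\}\le\kappa,
\end{equation}
then for some $G\in\mathcal G$
\begin{equation}\label{diss}
\EE\,\frac1{|G|}\int_G\mathbb I_{\{|v|>1/4\}}\,\kappa^{-2}|\nabla v|^2\,dx\,dt\ge\log^3L .
\end{equation}
\end{theorem}

We prove this by contradiction. \emph{In Sections~\ref{s3}--\ref{s6} we assume that along a sequence $\eps\to0$ there are solutions which satisfy \eqref{range} and \eqref{lip}, but violate \eqref{diss} for every $G\in\mathcal G$.} There we use the following conventions.
\begin{itemize}
\item $A\lesssim A'$ means that for each $c>0$ we have $A\le L^cA'+L^{-1/c}$ if $\eps$ is small.
\item A quantity is \emph{negligible} if it is at most $\exp(-L^c)$ for some $c>0$. An event is \emph{likely} if its probability tends to one.
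\item Estimates on an event are uniform on it. An estimate for all $k$ holds for each fixed $k$ and small $\eps$. It then holds for $k\le k(\eps)$ with some $k(\eps)\to\infty$, and this is its meaning in the definition of an event.
\item A function $F$ on $\R^n$, or on a ball of radius at least one, is \emph{regular} if $|\nabla^kF|\lesssim L^C$ for all $k\ge0$, with $C$ independent of $k$. By \eqref{LK} it then satisfies
\begin{equation}\label{interp}
\sup|\nabla^kF|\lesssim\sup|F|\qquad\forall k .
\end{equation}
\item $\theta=L^{-1/10}$ and $\Pi=L^\iota$, where $\iota>0$ is a small absolute constant, fixed in Section~\ref{s6}.
\end{itemize}

\section{Reduction to an equation for the phase}\label{s3}

With new standard complex Brownian motions $\beta=(\beta_d)$,
\[
dv=\Big(\Delta v+\frac i{2\kappa}(1-|v|^2)v\Big)dt+\kappa\,\bb(x)\cdot d\beta,\qquad\bb_d(x)=\frac{b_d}{\sigma}\varphi_d(x_0+\eps\sqrt\tau x).
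\]
The real vector $\bb(x)\in l^2$ satisfies $|\bb(0)|=1$. By \eqref{force} and \eqref{param}, $|\nabla^k\bb|\le C_k\kappa^k$ on $\BB_X$. Where $v\ne0$ we introduce
\[
z=(\phi,a),\qquad\phi=\kappa^{-1}\arg v,\qquad a=\frac{1-|v|^2}{2\kappa^2}.
\]
It\^o's formula gives
\begin{equation}\label{polar}
\begin{aligned}
d\phi&=\big(\Delta\phi+a-2\kappa^2|v|^{-2}\nabla a\cdot\nabla\phi\big)dt+\Im(v^{-1}\bb\cdot d\beta),\\
da&=\big(\Delta a+\mathcal P^2-|\bb|^2\big)dt-\kappa^{-1}\Re(\bar v\,\bb\cdot d\beta),
\end{aligned}
\end{equation}
where $\mathcal P^2=\kappa^{-2}|\nabla v|^2=|v|^2|\nabla\phi|^2+\kappa^2|v|^{-2}|\nabla a|^2$.

\begin{lemma}\label{entry}
There is an event $\Omega_*$ with $\PP(\Omega_*)\ge1-X^{-1/2}$, on which
\[
\big||v|-1\big|\le\kappa^{1/30},\qquad|\nabla^kz|\le\kappa^{-o(1)}\quad(k\ge1)
\]
in $[1,L^{10}]\times\BB_{X/2}$.
\end{lemma}

\begin{proof}
By \eqref{lip} and Chebyshev's inequality, outside an event of probability $\kappa+L^{11}/X$ we have
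\[
|\nabla v|\le\kappa^{-0.51},\qquad\int_0^{L^{10}}\!\!\int_{\BB_X}\mathbb I_{\{|v|>1/4\}}\mathcal P^2\le X^4=\kappa^{-o(1)} .
\]
Stochastic integrals are estimated as in Appendix~\ref{appA}, outside further events of probability $O(\kappa)$.

\smallskip\noindent
\textbf{Step 1} (the modulus). Let $F=\Upsilon(|v|)$, where $\Upsilon$ is smooth, non-decreasing, locally constant outside $[\frac13,3]$, and equals the identity on $[\frac12,2]$. Then
\[
dF=\big(\Delta F+O(\mathbb I_{\{|v|>1/4\}}|\nabla v|^2+\kappa^2)\big)dt+O(\kappa)\cdot d\beta .
\]
Let $F_r$ be the mollification of $F$ in $x$ at a scale $r\in[\kappa^{0.55},1]$. On any time interval of length $r^2$, the oscillation of $F_r(\cdot,x)$ is at most
\[
\kappa^{-o(1)}\big(r^{-3/2}\kappa+r^{-3}\kappa^2+\kappa\big)\le\kappa^{1/6}.
\]
The interval contains a time when $\int|\nabla F|^2dx\le\kappa^{2-o(1)}r^{-2}$. At this time Poincar\'e's inequality gives $|F_r(x)-F_{r'}(x')|\le\kappa^{1/6}$ for $r\le r'\le2r$ and $|x-x'|\le r$.

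At the smallest scale, $|F-F_r|\le C\kappa^{0.04}$. We join $(0,0)$, where $F=1$, to any point of $[0,L^{10}]\times\BB_{X-4}$ by going up the dyadic scales, across the cylinder, and down again. The chain has $\kappa^{-o(1)}$ links, so $|F-1|\le\kappa^{1/30}$.

\smallskip\noindent
\textbf{Step 2} (the gradient). Suppose that $\mathcal P\le A$ in a cylinder, where $1\le A\le\kappa^{-1.51}$. Differentiate \eqref{polar}. The source in the equation for $\nabla a$ is the gradient of a function $O(1+\mathcal P^2)$, plus a noise with coefficient $O(1+\mathcal P)$. Apart from $\nabla a$, the equation for $\nabla\phi$ has sources of the same form, multiplied by $\kappa$.

In each small cylinder of fixed size we subtract the heat potentials of these sources and apply \eqref{hom} to the rest. The potentials of the drifts are bounded by \eqref{pot}, with $M=\kappa^{-o(1)}$. The noises contribute at most $\kappa^{-o(1)}A$ to $\nabla a$ and $\kappa^{-o(1)}(1+\kappa A)$ to $\nabla\phi$. The last bound uses that the kernel of $te^{t\Delta}$ is bounded in $L^2_x$ for $t\le1$. Thus in a slightly smaller cylinder
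\[
|\nabla a|\le\kappa^{-o(1)}A^{8/5},\qquad\mathcal P\le C(|\nabla\phi|+\kappa|\nabla a|)\le\kappa^{-o(1)}\big(A^{4/5}+\kappa A^{8/5}\big).
\]
Since $\kappa A^{3/5}\le\kappa^{0.09}$, finitely many repetitions bring $A$ below any given negative power of $\kappa$. This proves the estimate for $k=1$. The usual parabolic bootstrap in H\"older spaces, applied to the differentiated system, then gives it for all $k$.
\end{proof}

Let $\varpi(t)=v(t,0)/|v(t,0)|$, with $\varpi=1$ if $v(t,0)=0$. Define
\[
dW=-\Im\big(\bar\varpi\,\bb(0)\cdot d\beta\big),\qquad dY=-\kappa^{-1}\Re\big(\bar\varpi\,\nabla\bb(0)\cdot d\beta\big).
\]
Since $\bb$ is real, $W$ is a standard Brownian motion and $Y$ is an independent Wiener process in $\R^n$, with $\gamma^2:=\EE|Y(1)|^2\le C$. Let $S_{t,s}\in SL_2(\R)$ solve
\begin{equation}\label{coc}
dS_{t,s}=(J\,dt+J^*dW)S_{t,s},\quad S_{s,s}=I,\qquad J=\begin{pmatrix}0&1\\0&0\end{pmatrix}.
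\end{equation}
Here $J^*$ is the transpose of $J$. By our standing assumption, Chebyshev's inequality and \eqref{mom}, there is a likely event $\Omega_1\subset\Omega_*$ on which
\begin{equation}\label{typ}
\int_1^T\!\!\int_{\BB_r}|\nabla\phi|^2\lesssim Tr^n,\qquad\|S_{t,s}\|\lesssim1\ \text{ if }|t-s|\le1 .
\end{equation}
Here $T,t,s\le L^{10}$, and either $1\le r\le L^{10}$ or $r=X/2$.

Once an initial time $t_1$ is fixed, we write $S_t=S_{t,t_1}$ and denote by $\ell(t)$ the first row of $S_t$. The second row is $\dot\ell$. Hence $\ell\wedge\dot\ell=1$ and $S_t^{-1}e_2=\ell^\perp$.

\begin{lemma}\label{reduce}
The event $\Omega_*$ can be decreased, keeping $\PP(\Omega_*)\ge1-\exp(-L^{1/2})$, so that the following holds on it. For each $t_1\in[1,L^9]$ there is an adapted $\R^2$-valued function $y$ on $[t_1,t_1+L^{1/3}]\times\BB_{L^{10}}$ such that
\begin{equation}\label{phase}
\cH y=\ell^\perp|\ell\cdot\nabla y|^2+\mathcal R .
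\end{equation}
Both $\mathcal R$ and $\nabla z-S_t\nabla y$ are negligible, together with all their $x$-derivatives.
\end{lemma}

\begin{proof}
\textbf{Step 1} (expansion). Let $\hat z=(\hat\phi,\hat a)=z-z(t,0)$. By Lemma~\ref{entry}, in every $C^k(\BB_{X/2})$,
\[
\bar v\,\bb=\bar v(t,0)\big(\bb(0)(1-i\kappa\hat\phi)+x\cdot\nabla\bb(0)\big)+O(\kappa^{2-o(1)}).
\]
So \eqref{polar} becomes
\[
d\hat z=\big(\Delta\hat z+J\hat z+e_2|\nabla\phi|^2+c(t)\big)dt+J^*\hat z\,dW+e_2\,x\cdot dY,
\]
up to a drift and a noise with coefficients $O(\kappa^{1/30-o(1)})$. Here $c(t)$ does not depend on $x$.

Take an integer $t_1$ and apply It\^o's formula to $S_t^{-1}\hat z$, noting that $(J^*)^2=0$. Define $y$ by subtracting from $S_t^{-1}\hat z$ the stochastic integrals and the integral of $S_t^{-1}c(t)$. As long as $\|S_t\|\le\exp(L^{3/4})$, we get in every $C^k$
\begin{equation}\label{pre}
\begin{gathered}
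\cH y=\ell^\perp|\nabla\phi|^2+O(\kappa^{1/40}),\qquad\nabla z=S_t(\nabla y+Z_t)+O(\kappa^{1/40}),\\
Z_t=\int_{t_1}^t\ell^\perp\otimes dY .
\end{gathered}
\end{equation}

\smallskip\noindent
\textbf{Step 2} ($\gamma\le\exp(-L^{0.6})$ for small $\eps$). Suppose the contrary along a subsequence, and choose $j$ with $\EE Y_j(1)^2\ge\gamma^2/n$. Take $t_1=1$, $T=L^{0.7}$, $r=X/L$, and consider the mean slope
\[
\mm(t)=\big[e^{(r^2-t)\Delta}\p_jz(t)\big](0)\in\R^2 .
\]
Here $\p_jz$ is cut off at $|x|=X/4$, which causes errors $O(e^{-cL^2})$. By \eqref{mom} it is likely that $\|S_t\|\le e^{CT}$ for $t\le T+1$. By \eqref{typ}, the nonlinear term in \eqref{pre} then changes $\mm$ by at most $e^{CT}L^C/X$. Hence
\[
\mm(t)=S_t\mm(1)+\int_1^tS_{t,s}e_2\,dY_j(s)+o(1),\qquad t\le T+1 .
\]
Given $\cF_1$ and $W$, the integral is Gaussian. By Lemma~\ref{lyap}, its total variance at $t=T$ is likely to exceed $\gamma^2e^{cT}$. So it is likely that $|\mm(T)|\ge e^{cT/3}$, and that $\mm(t)=S_{t,T}\mm(T)+O(L)$ on $[T,T+1]$.

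The random variable $\min_{|e|=1}\int_T^{T+1}|e_1\cdot S_{t,T}e|^2dt$ is positive, and its law does not depend on $\eps$. Thus $\int_T^{T+1}|e_1\cdot\mm|^2dt\ge e^{cT/3}$ is likely. But by \eqref{typ} this integral is at most $L^C$, a contradiction.

\smallskip\noindent
\textbf{Step 3} (conclusion). By \eqref{mom}, outside an event of probability $\frac12\exp(-L^{1/2})$, on all windows $[t_1,t_1+2L^{1/3}]$ with integer $t_1$ we have
\[
\|S_t\|\le\exp(CL^{1/2}),\qquad|Z_t|\le\gamma\exp(CL^{1/2}).
\]
The vector $\ell\cdot Z_t\in\R^n$ is $C^1$ in $t$, with derivative $\dot\ell\cdot Z_t$, because $\ell\cdot\ell^\perp=0$. Also $|\ell|^{-1}\le\|S_t\|$. We add to $y$ the linear function $\big(x\cdot(\ell\cdot Z_t)\big)\ell/|\ell|^2$. For $|x|\le L^{10}$ this changes $\nabla y$ and $\cH y$ by at most $\exp(-L^{0.55})$, and now $\nabla\phi=\ell\cdot\nabla y+O(\kappa^{1/40})$. This proves \eqref{phase}. For non-integer $t_1$ we multiply $y$ by the constant matrix $S_{t_1,\lfloor t_1\rfloor}$.
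\end{proof}

We replace $\Omega_1$ by its intersection with the new $\Omega_*$, and no longer distinguish between $\nabla z$ and $S_t\nabla y$. Before applying the heat semigroup we cut functions off at $|x|=L^9$. For the kernels used below, the resulting errors are negligible.

\section{A priori estimates for the phase equation}\label{s4}

This section is deterministic. Let $\ell$ be a $C^1$-curve with $\ell\wedge\dot\ell=1$, let $S_t$ be the matrix with rows $\ell,\dot\ell$, and let $S_{t,s}=S_tS_s^{-1}$. We consider a solution $y$ of \eqref{phase}, smooth in $x$, with $\mathcal R$ as in Lemma~\ref{reduce}, and put $z=(\phi,a)=S_ty$. The time interval is $[0,T]$, and we assume that
\[
T\lesssim1,\qquad\|S_0\|\le L^C,\qquad\|S_{t,s}\|\lesssim1\ \text{ for }|t-s|\le1 .
\]
We compare $\nabla y$ with bounded mild solutions, on all of $\R^n$, of the equation
\begin{equation}\label{Peq}
\cH P=\ell^\perp\otimes\nabla|\ell\cdot P|^2,\qquad P(t,x)\in\R^{2\times n}.
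\end{equation}

\begin{proposition}\label{apriori}
The following holds at distance at least $\Pi$ from the lateral boundary of the domain of $y$.
\begin{enumerate}
\item With an absolute constant $C_0$, for all $k\ge1$,
\[
|\nabla^kz(t,x)|\lesssim\big(1+\|\nabla\phi\|_{L^2([t-1,t]\times\BB_1(x))}\big)^{C_0k}.
\]
\item If $|\nabla\phi|\le1$ on $[t-1,t+1]\times\BB_1(x')$, then
\[
|\nabla\phi(t,x)|\lesssim(1+|x-x'|)^2,\qquad|\nabla a(t,x)|\lesssim(1+|x-x'|)^4 .
\]
\item Let $P$ solve \eqref{Peq}, let $|S_tP|\le\Pi^{-1}$, and let $P(0)=\nabla y(0)$ on $\BB_\rho(x')$. Then $\nabla y-P$ is negligible on $[0,T]\times\BB_{\rho-\Pi}(x')$. For $t\ge1$ so are its $x$-derivatives.
\end{enumerate}
\end{proposition}

Assertion (3) assumes nothing about the size of $y$ outside the ball. This is what makes it useful.

\begin{proof}
Let $h(t)=e_1\cdot S_{t,s}e_1$. On an interval $[s,s+r_0^2]$ with $r_0\gtrsim1$ we have $|h-1|\le\frac1{10}$. There the vector fields $p=\nabla\phi/h$ and $q=\nabla(ha-\dot h\phi)$ satisfy
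\begin{equation}\label{pq}
\cH p=\alpha_1(t)q+\mathcal R_1,\qquad\cH q=\alpha_2(t)\nabla|p|^2+\mathcal R_2,
\end{equation}
with $\alpha_1=h^{-2}$ and $\alpha_2=h^3$. The system keeps its form under the scaling
\[
(p,q)\mapsto(r^3p,r^5q)(r^2t,rx).
\]
So we may work at unit scale and assume that $\alpha_j\in[\frac12,2]$, $|\dot\alpha_1|\le1$, and the $\mathcal R_j$ are negligible. These properties survive further scalings with $r\le1$. The quantity $\lambda=|p|^{1/3}+|q|^{1/5}$ scales as an inverse length. Let $Q_r=(-r^2,r^2)\times\BB_r$ and $Q_r^-=(-r^2,0]\times\BB_r$.

\smallskip\noindent
\textbf{Step 1} (regularity). Let $M=1+\|p\|_{L^2(Q_1^-)}$. Subtracting the potentials of the sources and using \eqref{pot} and \eqref{hom}, we get
\[
\sup_{Q_{1/2}^-}|p|\le CM^{6/5}\big(1+\sup_{Q_1^-}|p|\big)^{4/5}.
\]
By scaling, the same holds for a pair $Q_r^-\subset Q_{r'}^-\subset Q_1^-$, with the constant $C(r'-r)^{-C}$. Since $4/5<1$, iteration with geometrically decreasing gaps gives $|p|\le CM^6$ in $Q_{3/4}^-$. The same two estimates now bound $q$, so
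\begin{equation}\label{reg}
\lambda\le CM^C\quad\text{in }Q_{1/2}^- .
\end{equation}
After a scaling which makes $\lambda\le1$, interior parabolic estimates bound all derivatives. This proves (1).

\smallskip\noindent
\textbf{Step 2} (a Harnack inequality). Let $\chi=\chi_0^8$, where $\chi_0\in C_0^\infty(Q_2)$ equals one on $Q_1$. Put
\[
\Phi(x)^2=1+\iint\alpha_2(t)\chi(t,x'-x)|p(t,x')|^2dx'dt .
\]
Two integrations by parts in \eqref{pq} give
\[
\nabla\Phi^2=\iint\chi\,\alpha_2\nabla|p|^2=\iint p\,\cH^*(\alpha_1^{-1}\cH^*\chi)+O(1).
\]
Since $|\cH^*(\alpha_1^{-1}\cH^*\chi)|\le C\chi^{1/2}$, the right-hand side is $O(\Phi)$. So $|\nabla\Phi|\le C$. Let $\Phi_r(x)$ be the same quantity for the solution rescaled by $r\le1$ around $(0,x)$. Then
\begin{equation}\label{harnack}
|\Phi_r(x)-\Phi_r(x')|\le C|x-x'|/r .
\end{equation}

\smallskip\noindent
\textbf{Step 3} (improved regularity). Now let $M=1+\|p\|_{L^2(Q_1)}$ and $r\le\frac14$. The integral of $\Phi_r^2$ over $\BB_{1/2}$ is at most $C(1+r^4M^2)$. So \eqref{harnack} gives $\Phi_r(0)\le C(r^2M+r^{-1})$. Thus the scaling by $r=\frac14M^{-1/3}$ replaces $M$ with $CM^{1/3}$.

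After $j$ such scalings the total scale is at least $c_jM^{-1/2}$, and $M$ has become $C_jM^{3^{-j}}$. Applying \eqref{reg} with a large fixed $j$, we obtain
\[
\lambda(0,0)\le CM^{2/3}.
\]
Together with \eqref{harnack} this shows that if $|p|\le1$ in $Q_{2r}$, then
\begin{equation}\label{growth}
\lambda(0,x)\le Cr^{-1}(1+|x|/r)^{2/3}.
\end{equation}
Assertion (2) follows.

\smallskip\noindent
\textbf{Step 4} (comparison of bounded solutions). Consider two solutions of \eqref{pq} on $\BB_\rho$, both with $\lambda\le C$. Suppose that their initial data and their errors $\mathcal R_j$ differ by at most $\mu\ge0$. Then their difference is at most
\begin{equation}\label{speed}
Ce^{Ct}\big(\mu+e^{|x|-\rho}\big).
\end{equation}
Indeed, the difference solves a linear system with bounded coefficients. Cut it off in a unit layer at the boundary of the ball, and use Duhamel's formula in the sup-norm with the weight $\mu+e^{|x|-\rho}$. In this norm the operators $e^{t\Delta}$ and $\sqrt t\,\nabla e^{t\Delta}$ are bounded by $Ce^{Ct}$.

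\smallskip\noindent
\textbf{Step 5} (no invasion). Let $D=\Pi^{1/2}$, and suppose that $|p|+|q|\le\Pi^{-1/2}$ on $\{0\}\times\BB_D$. We claim that $|p|+|q|<1$ on $[0,1]\times\overline{\BB_1}$.

Otherwise let $T'\le1$ be the first time when this fails. Divide $(0,T')$ into intervals $I_j$, $j\in\mathbb Z$, whose lengths $r_j^2$ equal their distances to $\{0,T'\}$. By \eqref{growth},
\[
\lambda\le\lambda_j:=CD^{2/3}r_j^{-5/3}\quad\text{on }I_j\times\BB_D .
\]
Suppose that at the left end of $I_j$ we have $|p|+|q|\le m_j\le c$ on $\BB_{\rho_j}\subset\BB_D$. Solve \eqref{pq} on $I_j\times\R^n$ with the same data and errors in $\BB_{\rho_j}$, extended by zero. This solution is bounded by $(1+Cr_j)m_j+Cr_j^2\sup|\mathcal R_{1,2}|$.

We compare the two solutions by \eqref{speed} with $\mu=0$, after the scaling by $\lambda_j^{-1}$. Put $\rho_{j+1}=\rho_j-D^{5/6}r_j^{1/3}$. On $I_j\times\BB_{\rho_{j+1}}$ we get the bound
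\[
m_{j+1}=(1+Cr_j)m_j+Cr_j^2\sup|\mathcal R_{1,2}|+C\lambda_j^5\exp\big((CD^{4/3}-cD^{3/2})r_j^{-4/3}\big).
\]
By continuity we can start the induction at a time close to $0$. The total loss of radius is $O(D^{5/6})$, and all $m_j$ are $O(\Pi^{-1/2})$. This contradicts the definition of $T'$.

To prove (3) we go through the intervals of length $r_0^2$ one by one. Suppose that $\nabla y-P$ is negligible on a ball at the start of an interval. By the claim, $(p,q)$ stays bounded on a smaller ball. By \eqref{speed}, the difference stays negligible on a ball whose radius is smaller by $O(\Pi^{1/2})$. There are $\lesssim1$ intervals, so the total loss of radius is less than $\Pi/2$, and the errors grow by a factor $\exp(L^{o(1)})$. Derivatives are treated by interpolation with the bounds of Step~1.
\end{proof}

\section{Blow-up of the phase}\label{s5}

We now show that two kinds of states are unlikely. From each of them the noise can force the solution out of $\Omega_*$, with a probability much larger than $1-\PP(\Omega_*)$.

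\begin{proposition}\label{blow}
For any $C_*,A_*\ge1$ there is $K=K(C_*,A_*)$, independent of $\iota$, such that the following holds if $\iota\le\iota_0(C_*)$. Put $\Xi=\Pi^{C_*}$. Let $t_*\in[2,L^4]$ be a stopping time, and let $x_*,D,\zeta$ be $\cF_{t_*}$-measurable, with
\[
|x_*|\le L^5,\qquad\Pi^{100}\le D\le\min(\Pi^{A_*},L^5),\qquad\zeta\ge L^{-C}.
\]
Then each of the following properties of $z=z(t_*)$ has probability $o(1)$.
\begin{itemize}
\item[(A)] On $\BB_{2D}(x_*)$ we have $|\nabla^kz|\le\Xi^k$ for all $k\ge1$, and $|\nabla z|\le\zeta\le\theta^{-1/2}\Pi^{-K}$. Moreover, $\|\nabla^2z\|_{\BB_D(x_*)}\ge\Pi^{20}\zeta/D$.
\item[(B)] On $\BB_1(x_*)$ we have $|\nabla^kz|\le\Xi^k$ for all $k\ge1$. Moreover, $\|\nabla z\|_{\BB_1(0)}\le\zeta$ and $|\nabla z(x_*)|\ge L^{30}\zeta$.
\end{itemize}
\end{proposition}

For the proof we pass to the fast variables
\[
t'=\Xi^2\theta^{-1}(t-t_*),\quad x'=\Xi x,\quad\phi'=\theta^2\Xi^{-2}\phi,\quad a'=\theta^3\Xi^{-4}a,
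\]
and drop the primes. The noise $dW$ in \eqref{coc} becomes $\varsigma\,dW$, where $\varsigma=\theta^{3/2}\Xi^{-3}\ge\theta^2$. We normalise $y$ and $S$ by
\[
y(0)=\theta^{5/2}\Xi^{-3}z(t_*),\qquad S_0=\operatorname{diag}(A_0,A_0^{-1}),\quad A_0=\Xi\theta^{-1/2},
\]
where $z(t_*)$ is the old function. On $\Omega_*$, up to a negligible error,
\begin{equation}\label{fast}
\p_ty=\theta\Delta y+\ell^\perp|\ell\cdot\nabla y|^2 .
\end{equation}
Eq.~\eqref{Peq} changes in the same way. Proposition~\ref{apriori} applies to $\theta^{-1}y(t,\sqrt\theta x)$. So its assertion (3) now requires $|S_tP|\le\theta^{1/2}\Pi^{-1}$, and the loss of radius is $\theta^{1/2}\Pi$.

A \emph{leg} is a time interval with length in $[1,13]$, on which a reference matrix solves
\[
\dot{\bar S}=(J+VJ^*)\bar S,\qquad V=\pm1 .
\]
We start with $\bar S_0=S_0$. If $V=-1$ the flow is a rotation. If $V=1$ it stretches the vector $(1,1)$ and contracts $(1,-1)$ at unit rate. In particular, $O(\log L)$ legs bring $S_0$ to any prescribed rotation without increasing the norm.

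Fix a small absolute $c_0>0$. By Lemma~\ref{track}, each successive leg is \emph{tracked} with conditional probability at least $\exp(-C\theta^{-4})$, and during tracked legs $\|S\bar S^{-1}-I\|\le c_0$.

Let $\mathcal A$ be the event (A) or (B). We will give a rule for choosing $O(\log L)$ legs, such that they cannot all be tracked on $\mathcal A\cap\Omega_*$. The rule looks only at the current state, and its choices can be made measurably. It stops if the state lacks a property which we derive from $\Omega_*$. Then
\[
\PP(\mathcal A)\exp(-CL^{0.4}\log L)\le1-\PP(\Omega_*)\le\exp(-L^{1/2}),
\]
and the proposition follows. So in the rest of the section we are on $\Omega_*$, all legs are tracked, and we look for a contradiction. All sizes $m,N,\varrho$ below are at least $L^{-C}$.

The contradiction comes from a flat spot.

\begin{lemma}\label{flat}
Let $\bar S$ equal $I$ or $S_0$, and let $A=\|\bar S\|$. Suppose that $|\nabla y|\le m$ on $\BB_r(\bar x)$, where $r=\Pi^{-3}$. Suppose also that $\nabla y$ is regular on a unit ball $\BB'\subset\BB_D(\bar x)$, where $\Pi^3\le D\le L^7$, and that $M=\|\nabla y\|_{\BB'}$ satisfies
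\[
\theta^{-1}D^4m\le M\le\theta A^{-3}.
\]
Then $O(\log L)$ further legs lead to a contradiction.
\end{lemma}

\begin{proof}
By \eqref{interp} the oscillation of $y$ on $\BB'$ is $\gtrsim M$. So there is a point $x'$ with $\BB_r(x')\subset\BB'$ and
\[
y(x')-y(\bar x)=M'e,\qquad|e|=1,\quad M'\gtrsim M .
\]

First we bring $\bar S$ to the rotation which takes $e$ to $(1,1)/\sqrt2$. Consider the solutions $P$ whose data are the restrictions of $\nabla y$ to $\BB_r(x')$ and to $\BB_r(\bar x)$. Since $\theta^{-1/2}A^3M\le\theta^{1/2}$, Duhamel's formula bounds them by $2M$ and $2m$. By Proposition~\ref{apriori}(3), $|\nabla y|\le3M$ and $|\nabla y|\le3m$ on the two balls of radius $r/2$. By \eqref{fast}, the mollification of $y$ at the scale $\theta^{1/3}$ changes at $x'$ and at $\bar x$ by $\lesssim\theta^{2/3}M+A^3M^2$. So at the end of this stage, which we call $t=0$,
\[
y(x')-y(\bar x)=M'e+O(\theta^{1/3}M).
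\]

Next we take $V=1$ for the time $T+1$, where $e^Tm=\theta^{1/2}\Pi^{-2}$. Now $\|S_{t,t'}\|\le Ce^{t-t'}$. The solution $P$ attached to $\bar x$ obeys
\[
|S_tP|_\infty\le Ce^tm+C\int_0^te^{t-t'}\big(\theta(t-t')\big)^{-1/2}|S_{t'}P|_\infty^2\,dt',
\]
so $|S_tP|\le Ce^tm$. Hence $|\nabla z|\le Ce^tm$ on $\BB_{r/4}(\bar x)$. Proposition~\ref{apriori}(2) now bounds $\nabla y$ everywhere by a power of $L$ for $0\le t\le T$, so the Gaussian tails below are negligible. It also gives
\begin{equation}\label{upper}
\phi(T,x')-\phi(T,\bar x)\lesssim\theta^{-1/2}D^3 .
\end{equation}

On the other hand,
\[
(\p_t-\theta\Delta)\big(\ell(T)\cdot y\big)=\big(\ell(t)\wedge\ell(T)\big)|\nabla\phi|^2 .
\]
The argument of $\ell$ increases, since $\ell\wedge\dot\ell=1$, and on $[0,T]$ it changes by at most $\pi/4+O(c_0)$. So $0\le\ell(t)\wedge\ell(T)\le Ce^{T-t}$. Also $|\ell(T)|\le Ce^T$ and $\ell(T)\cdot e\ge e^T/2$.

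We apply Duhamel's formula to $\ell(T)\cdot y$. At $x'$ we drop the non-negative source. At $\bar x$ the source contributes at most $Ce^{2T}m^2\le1$. Therefore
\[
\phi(T,x')-\phi(T,\bar x)\ge\tfrac13e^TM'-1\gtrsim\theta^{-1/2}\Pi^{-2}D^4 .
\]
This contradicts \eqref{upper}.
\end{proof}

Case (B) follows at once. There the new gradient is $\theta^{5/2}\Xi^{-4}$ times the old one, so $A_0^3M\le\theta$, and the lemma applies with $\bar x=0$ and $D=L^6$.

In case (A) we have to create a flat spot. We use \emph{cycles}, which start and end at $\bar S=I$ and depend on a unit vector $e$ and a number $A\gg1$. A cycle consists of five stages: rotate until $\bar Se=(1,1)/\sqrt2$; take $V=1$ for the time $\log A$; rotate for the time $\pi/2$; take $V=1$ for the time $\log A$; rotate back to $I$. The vector $\bar Se$ grows to length $A$, turns to the direction $(1,-1)$, and shrinks again. So
\begin{equation}\label{cyc}
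|S_te|\le CA,\qquad|S_te^\perp|\le C,\qquad s:=\int(\ell\cdot e)^3dt\asymp A^3 .
\end{equation}

\begin{lemma}\label{cycle}
Let $\nabla y$ be regular on a ball $\BB$ of radius at least $3$, and put $f=e\cdot y$. Suppose that $|\nabla y|\le\varrho$ and $|\nabla^2f|\le2N$ on $\BB$, and that
\begin{equation}\label{small}
\Theta:=A^3\varrho\ge1,\qquad\varrho\,\Theta^{10}\le\theta .
\end{equation}
Then after the cycle, on the concentric ball with radius smaller by $2$, the new state is
\begin{equation}\label{shear}
y^+=\tilde y+s\,e^\perp|\nabla\tilde f|^2+E,\qquad\tilde f=e\cdot\tilde y .
\end{equation}
All terms have regular gradients, and
\[
|\nabla(e\cdot E)|\lesssim\theta^{1/3}s^{-1},\qquad|\nabla E|\lesssim\theta^{1/3}s^{-1}+\theta sN^2 .
\]
For each unit vector $e'$ we have $|\nabla(e'\cdot(\tilde y-y))|\lesssim\theta\|\nabla^2(e'\cdot y)\|_\BB$.

Suppose in addition that $|\nabla y|\le m\le\varrho$ on $\BB_r(\bar x)\subset\BB$, where $\Pi^{-3}\le r\le1$ and $A^3m\le r/\Pi$. Then $|\nabla y^+|\le2m$ on $\BB_{r/2}(\bar x)$.
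\end{lemma}

\begin{proof}
Condition \eqref{small} gives $A\ge\Theta^3\theta^{-1/3}$ and $A\varrho\le\theta^{2/3}$. Let $\chi$ be a cut-off which varies in a unit layer at the boundary of $\BB$. Let $P$ be the solution with data $\chi\nabla y$, and let $\bar P(t)=e^{\theta t\Delta}P(0)$. We mark the components along $e$ and $e^\perp$ by the indices $1$ and $2$. Then
\[
(\p_t-\theta\Delta)P_1=-\ell_2\nabla|\ell\cdot P|^2,\qquad(\p_t-\theta\Delta)P_2=\ell_1\nabla|\ell\cdot P|^2 .
\]

Suppose that $|S_tP|\le C_1A\varrho$ up to some time, with a large constant $C_1$. We use Duhamel's formula and the inequality $|\nabla^k(F^2)|_\infty\le C_k|F|_\infty|\nabla^kF|_\infty$. Since $\theta^{-1/2}A\varrho\to0$, they show that in unit time $|\nabla^kS_tP|_\infty$ grows at most by a factor independent of $k$. So $P$ is regular, and \eqref{interp} applies to all expressions below. It gives
\[
|P_1-\bar P_1|\lesssim A^2\varrho^2=\varrho\Theta/A,\qquad|P_2|\lesssim\Theta\varrho .
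\]
By \eqref{cyc} this improves the assumed bound, which therefore holds during the whole cycle.

It follows that $|\ell\cdot P-\ell_1\bar P_1|\lesssim\Theta\varrho$. So replacing $|\ell\cdot P|^2$ by $\ell_1^2|\bar P_1|^2$ changes $P_2$ by
\[
\lesssim A^2\Theta\varrho^2=\varrho\Theta^2/A\le C\theta^{1/3}s^{-1}.
\]
The same bound holds for $P_1-\bar P_1$. Next, $(\p_t-\theta\Delta)|\bar P_1|^2=-2\theta|\nabla\bar P_1|^2$. Let $T$ be the length of the cycle. Away from the layer, $e^{\theta(T-t)\Delta}|\bar P_1(t)|^2$ therefore differs from $|\bar P_1(T)|^2$ by $\lesssim\theta N^2$.

Now \eqref{shear} follows from Proposition~\ref{apriori}(3). Here $\tilde y=e^{\theta T\Delta}(\chi y)$, with $y$ normalised to vanish at the centre of $\BB$. The bound on $\tilde y-y$ follows from \eqref{interp}.

For the last assertion we cut off in the outer quarter of $\BB_r(\bar x)$ instead. Each derivative now costs a factor $r^{-1}$, and the same argument gives $|P-\bar P|\lesssim A^3m^2/r\le m/\Pi$.
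\end{proof}

\begin{proof}[Proof of Proposition~\ref{blow} in case (A)]
We write $D$ for its value $\Xi D$ in the fast variables, and we centre the balls at $x_*$.

We say that a component $f=e\cdot y$, $|e|=1$, has \emph{type} $(N,\Gamma)$ if for some $\rho$ and some $g\gtrsim D$ the gradient $\nabla y$ is regular on $\BB_{\rho+g}\subset\BB_{2D}$ and
\[
\|\nabla^2f\|_{\BB_\rho}=N,\qquad\|\nabla f\|_{\BB_{\rho+g}}\lesssim\Gamma N .
\]
Hessians are measured in the operator norm. We always have $1\le\Gamma\le\Pi^{-8}D$.

By \eqref{interp}, $\|\nabla^2f\|_{\BB_{\rho+g}}\le L^7N$. So if we divide the shell into $C\log L$ equal shells, then across one of them this norm at most doubles. Passing to that shell can only increase $N$. Thus we may and will assume that
\[
\|\nabla^2f\|_{\BB_{\rho+g}}\le2N,\qquad\text{and so}\quad\|\nabla^3f\|_{\BB_{\rho+g}}\lesssim N .
\]
We put $\varrho=\|\nabla y\|_{\BB_{\rho+g}}$. Condition \eqref{small} will be checked in Step~6.

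\smallskip\noindent
\textbf{Step 1} (start). At $t=0$ some component has type $(N,\Gamma)$ with
\[
\Gamma=\Pi^{-20}D,\qquad\varrho\lesssim\Gamma N,\qquad\varrho\lesssim\theta^2\Pi^{-K}.
\]
We bring $\bar S$ from $S_0$ to $I$. As in Lemma~\ref{cycle}, $\nabla y$ deviates from the heat flow by $\lesssim A_0^3\varrho^2\le\theta^{1/2}\Pi^{-K}\varrho$. This is $\lesssim\theta^{1/2}N$ if $K\ge A_*+C_*$. So the displayed properties persist.

\smallskip\noindent
\textbf{Step 2} (the basic operation). Run a cycle with $A^3=\Pi^{60}\varrho/N^2$. Then choose $h$ with $|h|\le3N$, and let $f^+$ be the component of $y^+$ in the direction of $e^\perp-2she$. By Lemma~\ref{cycle},
\begin{equation}\label{op}
f^+=c_+(F+E'),\qquad F=|\nabla\tilde f|^2-2h\tilde f,
\end{equation}
where $c_+=s(1+4s^2h^2)^{-1/2}\gtrsim N^{-1}$ and
\[
|\nabla E'|+|\nabla^2E'|\lesssim\Pi^{-60}N^2,\qquad|\nabla F|\lesssim\Gamma N^2,\qquad\varrho^+\lesssim\Theta\varrho .
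\]
We claim that
\begin{equation}\label{square}
\big\|\nabla^2|\nabla\tilde f|^2\big\|_{\BB_{\rho+g/4}}\ge N^2 .
\end{equation}
Take $x'\in\overline{\BB_\rho}$, a directional derivative $\p$ along a unit vector, and a sign, such that $\pm\p^2\tilde f(x')\ge0.9N$. Maximise $\pm\p^2\tilde f-100N|x-x'|^2/g^2$ over $\BB_{g/4}(x')$. The maximum is interior, and at it $|\p^2\tilde f|\ge0.9N$ and $|\nabla\p^2\tilde f|\le CN/g$. Since $|\nabla\tilde f|\lesssim\Pi^{-8}gN$, at this point
\[
\p^2|\nabla\tilde f|^2=2|\nabla\p\tilde f|^2+2\nabla\tilde f\cdot\nabla\p^2\tilde f\ge N^2 .
\]
This proves \eqref{square}. So the operation with $h=0$ preserves $\Gamma$.

\smallskip\noindent
\textbf{Step 3} (an almost critical point). Take any $\bar x\in\BB_\rho$, and put $\alpha=|\nabla f(\bar x)|/N\lesssim\Pi^{-20}D$. Apply the operation with $h=0$. Since $F\ge0$, minimising $F+16F(\bar x)|x-\bar x|^2/g^2$ gives a point within $g/4$ of $\bar x$ at which $|\nabla F|\le8F(\bar x)/g$. We take it as the new $\bar x$. By \eqref{square},
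\[
\alpha^+\lesssim\alpha^2/D+\Pi^{-60}.
\]
So $\alpha/D$ is squared at each repetition. After a number of repetitions which depends only on $A_*+C_*$, we have $\alpha\lesssim\Pi^{-60}$. From now on $\bar x$ is fixed.

\smallskip\noindent
\textbf{Step 4} (removing the Hessian at $\bar x$). Our aim is
\begin{equation}\label{deg}
|\nabla f(\bar x)|\le\Pi^{-40}N,\qquad|\nabla^2f(\bar x)|\le\Pi^{-2}N .
\end{equation}
Suppose inductively that $\Gamma=\Pi^{4j-20}D$, and that $|\nabla f(\bar x)|$ and $j$ eigenvalues of $\nabla^2f(\bar x)$ are $\lesssim\Pi^{4j-60}N$ in modulus. This is true for $j=0$. If \eqref{deg} fails, we apply the operation, taking for $h$ the eigenvalue of $H=\nabla^2\tilde f(\bar x)$ with the largest modulus. Then $|h|\ge\frac12\Pi^{-2}N$, and
\[
\nabla F(\bar x)=2(H-h)\nabla\tilde f(\bar x),\qquad\nabla^2F(\bar x)=2H(H-h)+2\nabla^3\tilde f(\bar x)\cdot\nabla\tilde f(\bar x).
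\]
So $|\nabla F(\bar x)|$ and $j+1$ eigenvalues of $\nabla^2F(\bar x)$ are $\lesssim\Pi^{4j-60}N^2$. It remains to show that $F$ has not become flat everywhere:
\begin{equation}\label{nondeg}
\|\nabla^2F\|_{\BB_{g/4}(\bar x)}\ge h^2/10 .
\end{equation}

Assume the contrary, and put $\psi=(\tilde f-\tilde f(\bar x))/h$. Taylor's formula for $F$ gives
\[
|\nabla\psi|^2\ge2\psi-r^2/10\quad\text{on }\BB_r(\bar x),\qquad\Pi^{-3}\le r\le g/4 .
\]
Consider the point at distance $r=\Pi^{-3}$ from $\bar x$ along the eigenvector for $h$. There $\psi>r^2/3$, because $|\nabla^3\psi|\lesssim\Pi^2$. From this point follow the gradient line of $\psi$ with unit speed, using $r$ as the parameter. The line stays in $\overline{\BB_r(\bar x)}$. As long as $\psi\ge r^2/3$,
\[
\frac{d\psi}{dr}=|\nabla\psi|\ge\big(\tfrac23-\tfrac1{10}\big)^{1/2}r>\tfrac23r .
\]
So the inequality $\psi>r^2/3$ persists up to $r=g/4$. There $|\nabla\tilde f|\ge|h|g/6\gtrsim\Pi^{-2}DN$. This contradicts $|\nabla\tilde f|\lesssim\Gamma N$ and proves \eqref{nondeg}.

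Thus the inductive hypothesis holds for $j+1$. After at most $n\le3$ operations we reach \eqref{deg}.

\smallskip\noindent
\textbf{Step 5} (amplification). Let $r=\Pi^{-2}$, and apply the operation with $h=0$ once more. By \eqref{deg}, on $\BB_r(\bar x)$ we have $|\nabla^2\tilde f|\lesssim rN$ and $|\nabla\tilde f|\lesssim r^2N$. So $|\nabla F|\lesssim r^3N^2$ there. The gradient of the other component $e\cdot y^+$ is $\lesssim\varrho\asymp\Pi^{-60}sN^2$. Hence the whole new state, with the new $N$, satisfies
\begin{equation}\label{amp}
|\nabla^2y|\lesssim N,\quad|\nabla y|\lesssim\Gamma N\quad\text{on }\BB_{\rho+g},\qquad|\nabla y|\le m\quad\text{on }\BB_r(\bar x),
\end{equation}
where $m=\Pi^{-5}N$.

Now we run cycles with $A^3=\Pi/N$, each time taking $e^\perp\cdot y^+$ as the next $f$. By \eqref{shear} and \eqref{square}, each cycle gives
\[
N^+\ge c\Pi N,\qquad\varrho^+\lesssim\Pi\Gamma N .
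\]
Since $A^3m\le\Pi^{-4}$, the last assertion of Lemma~\ref{cycle} applies. So \eqref{amp} persists, with $m$ doubled and $r$ halved. We stop as soon as $N\ge\theta^{-1}D^5m$. This takes a number of cycles which is bounded as $\eps\to0$. At that moment $r\ge\Pi^{-3}$ and
\[
\theta^{-1}D^5m\lesssim\varrho\lesssim\Pi\Gamma\theta^{-1}D^5m .
\]

\smallskip\noindent
\textbf{Step 6} (choice of $K$). Before \eqref{amp} we made a number of operations which is bounded in terms of $A_*+C_*$. In each of them
\[
\Theta=\Pi^{60}(\varrho/N)^2,\qquad\varrho^+\lesssim\Theta\varrho,\qquad N^+\gtrsim\Pi^{-4}N .
\]
After \eqref{amp} we have $\Theta\lesssim\Pi\Gamma$, and $m$ grows only by a constant factor. So there is $K_1=K_1(C_*,A_*)\ge A_*+C_*$ such that, throughout the construction,
\[
1\le\Theta\le\Pi^{K_1},\qquad\varrho\le\theta\,\Pi^{K_1-K}.
\]
With $K=11K_1$, condition \eqref{small} holds at every step, by induction. Finally we apply Lemma~\ref{flat} with $A=1$, $M=\varrho$, and $4D$ in place of $D$. This gives the contradiction.
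\end{proof}

\section{Lower bound for the local dissipation}\label{s6}

Here we complete the proof of Theorem~\ref{local}. In Steps 1--3 we show that $\nabla z$ must stay very small for a long time. In Step~4 we show that the linear instability forbids this.

The absolute constant $C_*$ is given by Step~1. We fix $\iota\le\iota_0(C_*)$ so small that $\Pi^{102}\le L$ and $8\Xi\le\theta^{-1/2}\Pi^{-K(C_*,101)}$. Then we fix $K_*\ge200$ so large that $8L^{-K_*/2}\le\Pi^{-K(C_*,5/\iota)}$. Put
\[
D(t)=\Pi^{100}t,\qquad\rho(t)=\tfrac12K_*D(t)\log L,\qquad\mathcal N(t)=\max_{|x|\le\rho(t)}e^{-|x|/D(t)}|\nabla z(t,x)|,
\]
with $\mathcal N=\infty$ if $v$ vanishes in the ball. Consider the stopping time
\[
t_*=\min\big(L^4,\ \inf\{t\ge2:\mathcal N(t)\ge L^{-K_*}\}\big).
\]
In Steps 1--3 we work on $\Omega_1\cap\{t_*<L^4\}$ and show that this event has probability $o(1)$. By \eqref{typ} and Proposition~\ref{apriori}(1), on $\Omega_1$
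\begin{equation}\label{poly}
|\nabla z|\le L^{C_2}\quad\text{in }[2,L^5]\times\BB_{2L^9}.
\end{equation}

\smallskip\noindent
\textbf{Step 1} (regularity at $t_*$). With an absolute constant $C_*$, we have $|\nabla^kz(t_*)|\le\Xi^k$ on $\BB_{\rho(t_*)+1}$ for all $k\ge1$.

If $t_*\le4$, this follows from \eqref{typ} and Proposition~\ref{apriori}(1). If $t_*>4$, then $|\nabla z|\le L^{-K_*/2}$ on $[t_*-2,t_*]\times\BB_{\rho(t_*-2)}$. Each point of $\BB_{\rho(t_*)+2}$ is at distance $\lesssim\Pi^{100}$ from a ball of radius $2\Pi$ which lies in $\BB_{\rho(t_*-2)}$. By assertion (3) of the proposition, $|\nabla\phi|\le1$ on the concentric unit ball up to the time $t_*+1$. By assertion (2), $|\nabla\phi|\lesssim\Pi^{200}$ on $[t_*-1,t_*]\times\BB_{\rho(t_*)+2}$. Now assertion (1) applies.

\smallskip\noindent
\textbf{Step 2} (the state is nearly affine). Let $x_*$ be a point where the maximum in $\mathcal N(t_*)$ is attained, and let $D=D(t_*)$. If $|x_*|\ge\rho(t_*)/2$, then (B) holds with $\zeta=2\mathcal N(t_*)$. Otherwise
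\[
|\nabla z(t_*)|\le\zeta:=8|\nabla z(t_*,x_*)|\quad\text{on }\BB_{2D}(x_*).
\]
If $t_*=2$, then $\zeta\le8\Xi$ and $D\le\Pi^{101}$. If $t_*>2$, then $\zeta\le8L^{-K_*/2}$ and $D\le L^5$. In both cases $\zeta$ obeys the bound in (A). So by Proposition~\ref{blow}, outside an event of probability $o(1)$ we have $|x_*|<\rho(t_*)/2$ and
\begin{equation}\label{affine}
|\nabla^2z(t_*)|\le\Pi^{20}\zeta/D\quad\text{on }\BB_D(x_*).
\end{equation}

\smallskip\noindent
\textbf{Step 3} (a nearly constant slope grows). Put $r=\Pi^{-21}D$ and count time from $t_*$. By \eqref{affine} and \eqref{poly}, for some $j$ the mean slope
\[
\mm(t)=\big[e^{(r^2-t)\Delta}\p_jz(t)\big](x_*)
\]
satisfies $|\mm(0)|\ge c\zeta$. Let $\mu(t)=|S_t\mm(0)|$ and $T=C\log L$, with $C$ large. By Lemma~\ref{lyap} and the strong Markov property, outside an event of probability $o(1)$
\[
\|S_{t,s}\|\lesssim\mu(t)/\mu(s)\quad(s\le t\le T),\qquad\mu(T)\ge L^{C_2+1}.
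\]
By \eqref{phase}, up to a negligible error,
\[
\mm(T)=S_T\mm(0)+\int_0^TS_{T,s}e_2\,F(s)\,ds,\qquad F(s)=\big[\p_je^{(r^2-s)\Delta}|\nabla\phi(s)|^2\big](x_*).
\]

Let $T_1\ge0$ be the first time when $\mu\ge\Pi^{-2}$. For $s<T_1$, Duhamel's formula shows that the solution of \eqref{Peq} with data $\mathbb I_{\BB_{2D}(x_*)}\nabla y(0)$ satisfies $|S_sP|\lesssim\mu(s)$. So by Proposition~\ref{apriori}(3), $|F(s)|\lesssim\mu(s)^2\le\Pi^{-2}\mu(s)$.

For $s\ge T_1$ we have $\mu(s)\gtrsim\Pi^{-2}$, because $\|S_{s,T_1}\|\ge1$. Also, by \eqref{typ},
\[
\int_0^T|F|\,ds\lesssim r^{-n-1}t_*D^n\le\Pi^{84}t_*/D=\Pi^{-16}.
\]
Hence $|\mm(T)-S_T\mm(0)|\lesssim\Pi^{-2}\mu(T)$. So $|\mm(T)|\ge\frac12L^{C_2+1}$, which contradicts \eqref{poly}.

We conclude that $t_*=L^4$ is likely. In particular, with $\zeta=L^{-100}$ it is likely that
\begin{equation}\label{quiet}
\big||v|-1\big|\le\kappa^{1/30},\qquad|\nabla z|\le\zeta\qquad\text{in }[L^3,L^4]\times\BB_{L^3}.
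\end{equation}

\smallskip\noindent
\textbf{Step 4} (instability). We have $\varphi_{(2,1,\dots,1)}=2\cos x_1\,\varphi_{(1,\dots,1)}$. So by \eqref{force} and \eqref{param} there is a unit vector $\mathbf n\in l^2$, supported on these two modes, such that
\[
\mathbf n\cdot\bb(x)=\kappa\mu x_1\big(1+O(\kappa|x|)\big),\qquad\eps^3\le|\mu|\le C .
\]
Let $t_1=L^3$ and $t_2=t_1+1/L$. Let $v'$ be the solution with the same initial data as $v$, driven by $d\beta+\mathbb I_{[t_1,t_2]}\varpi\mathbf n\,dt$. By Girsanov's theorem, the laws of $v$ and $v'$ are at distance $O(L^{-1/2})$ in total variation. So it is likely that both solutions satisfy \eqref{quiet}.

Put $\psi=z'-z$, so that $\psi(t_1)=0$. We stop when \eqref{quiet} fails for one of the solutions, or when $\|\psi\|_{\BB_{L^3}}$ reaches $\kappa^{-1/2}$. Until then, subtracting the two systems \eqref{polar} gives
\[
d\psi=\big(\Delta\psi+J\psi-\mathbb I_{[t_1,t_2]}\mu x_1e_2+F\big)dt+J^*\psi\,dW+G\,d\beta,
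\]
where
\[
|F|\le C\zeta\big(|\psi|+|\nabla\psi|+\mathbb I_{[t_1,t_2]}|\mu x|\big),\qquad|G|\le\zeta|\psi| .
\]
We cut $\psi$ off in the region $|x|\ge L^3/2$ and use the norm $\|\psi\|_*^2=\int|\psi|^2e^{-|x|/L}dx$. In this norm the cut-off causes errors $O(e^{-cL^2})$, and $e^{t\Delta}$ is bounded by $2$ for $t\le L^2$. After the stopping time we continue $\psi$ by the same equation, without $F$, $G$ and the cut-off errors.

Write $\psi_k=\psi(t_2+k)$, count time from $t_2$, and let $T=\lfloor L^{3/2}\rfloor$. Define $r_k$ by
\[
\psi_{k+1}=S_{k+1,k}\,e^\Delta\psi_k+r_k .
\]
The standard energy estimate gives
\[
\EE\Big(\zeta^{-2}\|r_k\|_*^2+\sup_{[k,k+1]}\|\psi\|_*^2\,\Big|\,\cF_k\Big)\le C\|\psi_k\|_*^2+e^{-cL^2}.
\]
So it is likely that for all $k\le T$
\[
\zeta^{-1}\|r_k\|_*+\sup_{[k,k+1]}\|\psi\|_*\le L\|\psi_k\|_*+e^{-cL^2}.
\]
The same estimate on $[t_1,t_2]$ shows that it is likely that $\|\psi\|_*\le L^4$ there, and that
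\[
\|\psi_0-\mathbf vx_1\|_*\le\zeta L^2\|\mathbf vx_1\|_*,\qquad|\mathbf v|\asymp|\mu|/L .
\]
Here $\mathbf v=-\mu\int_{-1/L}^0S_{0,s}e_2\,ds$.

We apply Lemma~\ref{lyap} to $\mathbf v/|\mathbf v|$. Since $e^\Delta x_1=x_1$, induction on $k$ gives, on a likely event,
\[
\|\psi_k-S_k\mathbf vx_1\|_*\le\zeta L^9\|S_k\mathbf vx_1\|_*,\qquad k\le T .
\]
As $e^{cT}\gg\eps^{-4}$, there is a first $k\le T$ with $|S_k\mathbf v|\ge1$, and for it $|S_k\mathbf v|\le T$. Up to this time $\|\psi\|_*\le L^C$. Together with $|\nabla\psi|\le2\zeta$, this shows that the level $\kappa^{-1/2}$ has not been reached. So we have not stopped, and
\[
\|\psi_k-S_k\mathbf vx_1\|_{L^2(\BB_1)}\le\zeta L^{14}.
\]
This is impossible, since $|\nabla\psi_k|\le2\zeta$ on $\BB_1$ and $|S_k\mathbf v|\ge1$. Theorem~\ref{local} is proved.\qed

\section{Upper and lower bounds for Sobolev norms}\label{s7}

\begin{proof}[Proof of assertion (1) of Theorem~\ref{main}]
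Fix $\delta>0$ and an even $p\ge2000/\delta$. Let $s_0=\eps^2t_0$ and
\[
[f]=\EE\int_0^\infty\omega(s)f(s)\,ds,\qquad\omega(s)=\exp(-c_p\eps^2|s-s_0|),
\]
with a small $c_p>0$. By \eqref{Lp} and \eqref{hardy},
\[
\EE\int|w(s)|^{p+2}dx\le C\big(\eps^{-1}(1+|u_0|_\infty)\big)^{p+2}\qquad\forall s\ge0 .
\]
So the brackets below are finite. By \eqref{t0}, this bound times $\omega(2)$ tends to zero. Integrating \eqref{Lp} against $\omega$, and absorbing the term with $\omega'$ by \eqref{hardy}, we get
\begin{equation}\label{bal}
[\cD_p]\le1+C_p\Big[\mathbb I_{\{s\ge2\}}\int\sigma^2|w|^pdx\Big].
\end{equation}
We split the last integral into four parts according to $R=|w(s,x)|$.

i) The points with $R<\eps^{-\delta}$ contribute at most $C\eps^{-2-\delta p}$.

ii) By \eqref{hardy}, the points with $R>\cK\sigma\dd/\eps$ contribute at most $C_p\cK^{-2}[\cD_p]$. We fix $\cK$ so large that this is absorbed in \eqref{bal}.

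At the remaining points \eqref{range} holds. There we condition on $\cF_s$ and use the Markov property.

iii) Suppose that \eqref{lip} fails. Put $U(s)=\sup_{[s,s+1/\eps]}(\eps|\nabla w|_\infty)^{1/2}$. The inequality $|\nabla v|>\kappa^{-0.51}$ implies $U>R^{1.005}$. So by \eqref{param}
\[
\EE\big(U^p\mid\cF_s\big)\ge\eps^{2-p\delta/200}R^p .
\]
By \eqref{smooth} and \eqref{hardy}, $[\mathbb I_{\{s\ge2\}}U^p]\le C\eps^{-6}(1+[\cD_p])$. So these points contribute at most $C\eps^2(1+[\cD_p])$.

iv) At all other points Theorem~\ref{local} applies. Let $2^j\le R<2^{j+1}$. We write the cylinders $G\in\mathcal G$ in the variables of \eqref{weq}, and enlarge them by a bounded factor, replacing $R$ with $2^j$ in the definition of $\tau$. This gives non-random cylinders $G_j(s,x)$, and
\[
\sigma^2R^p\le\frac{C_p}{\log^3L}\sum_{G\in\mathcal G}\EE\Big(\frac1{|G_j|}\int_{G_j}2^{jp}\,\mathbb I_{\{|w|>2^{j-2}\}}\,\eps^2|\nabla w|^2\,\Big|\,\cF_s\Big).
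\]
By \eqref{param} the cylinders have radii $o(\dd(x))$ and lengths at most $\eps^{-1}$. So $\sigma$ and $\omega$ vary on each of them by a bounded factor, and for given $G$ and $j$ the cylinders which contain a given point have comparable sizes. We integrate in $(s,x)$, use Fubini's theorem, and sum over $j$, noting that $\sum_j2^{jp}\mathbb I_{\{|w|>2^{j-2}\}}\le C_p|w|^p$. Since $\mathcal G$ has $O(\log^2L)$ members, the contribution is at most $C_p[\cD_p]/\log L$.

Thus $[\cD_p]\le C\eps^{-2-\delta p}$ for small $\eps$. Now \eqref{hardy} and \eqref{smooth} give
\[
\EE\sup_{[s_0,s_0+\eps^{-2}]}\big(\eps^k|\nabla^kw|_\infty\big)^{\frac p{k+1}}\le C\eps^{-7-\delta p}.
\]
If $p\ge q(k+1)$, then by H\"older's inequality the $q$-th moment of $\sup\eps^k|\nabla^kw|_\infty$ is at most $C\eps^{-q(k+1)(\delta+7/p)}$. Since $\delta$ is arbitrary and $u=\eps w$, assertion (1) follows.
\end{proof}

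\begin{proof}[Proof of assertion (2)]
The upper bound follows from (1) for integer $m$, and by interpolation for all $m\ge0$. It\^o's formula gives
\[
\frac d{dt}\EE\|u\|_0^2=2\nu\big(B_0-\EE\|u\|_1^2\big).
\]
By (1), $\EE\|u\|_0^2\to0$ at both ends of $[t_0,t_0+1/\nu]$. Hence
\begin{equation}\label{B0}
\lla\|u\|_1^2\rra\to B_0>0 .
\end{equation}
For $m\ge1$ we use
\[
\lla\|u\|_1^2\rra\le\lla\|u\|_0^2\rra^{1-1/m}\lla\|u\|_m^2\rra^{1/m}.
\]
For $m<1$ we interpolate $\|u\|_1$ between $\|u\|_m$ and $\|u\|_2$. In both cases \eqref{B0} and the upper bound for the other norm give the lower bound.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c1} and~\ref{c2}]
Let $u_0$ have the law $\mu_\nu$. As $t_0\to\infty$, the probability of \eqref{t0} tends to one. By stationarity, the lower bound in assertion (2) passes to $\mu_\nu$. The upper bound passes to the integral of $\min(\|u\|_m^2,N)$ for each $N$, and then to that of $\|u\|_m^2$. This proves Corollary~\ref{c1}.

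Let $\Lambda_\pm=\nu^{-1/4\mp\delta}$. The modes with $|d|<\Lambda_-$ contribute at most $\Lambda_-^2\lla\|u\|_0^2\rra$ to \eqref{B0}, and those with $|d|>\Lambda_+$ contribute at most $\Lambda_+^{-2}\lla\|u\|_2^2\rra$. Both quantities are $O(\nu^\delta)$.

The upper bounds for the structure functions follow from assertion (1) with $k=0,1$. For $n\ge2$, the mean of $|e^{ild\cdot e}-1|^2$ over $e\in S^{n-1}$ is at least $c\min(1,l^2|d|^2)$. So the structure function with $q=2$ is at least
\[
c\min(l^2,\Lambda_+^{-2})\sum_{|d|\le\Lambda_+}|d|^2\lla|u_d|^2\rra\ge c'\nu^{2\delta}\min(l,\nu^{1/4})^2 .
\]
For $q>2$ the lower bound follows from H\"older's inequality. For $q<2$ it follows by interpolating the second moment between the $q$-th and the fourth.
\end{proof}

\appendix

\section{Some estimates}\label{appA}

On $\R^n$, or on a ball of radius at least one, the Landau--Kolmogorov inequality reads
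\begin{equation}\label{LK}
|\nabla^kF|_\infty\le C_j\big(|F|_\infty+|F|_\infty^{1-k/j}|\nabla^jF|_\infty^{k/j}\big),\qquad k\le j .
\end{equation}
Taking $j$ large we get \eqref{interp}.

Let $n\le3$, $\frac12\le\alpha(t)\le2$ and $|\dot\alpha|\le1$. Suppose that $|F|\le A^2$ and $\iint|F|\le M^2$ on a time interval of length at most one. Then the heat potentials with zero initial data satisfy
\begin{equation}\label{pot}
|\nabla\cH^{-1}F|\le CM^{2/5}A^{8/5},\qquad|\nabla\cH^{-1}\alpha\cH^{-1}F|\le CM^{6/5}A^{4/5}.
\end{equation}
To see this, split the integrals at the time lag $t_1=(M/A)^{4/5}$. The first is at most $C(t_1^{1/2}A^2+t_1^{-2}M^2)$, and the second is at most $C(t_1^{3/2}A^2+t_1^{-1}M^2)$.

If $\cH p=\alpha q$ and $\cH q=0$ in $Q_1^-$, then
\begin{equation}\label{hom}
\sup_{Q_{1/2}^-}(|p|+|q|)\le C\|p\|_{L^2(Q_1^-)}.
\end{equation}
Indeed, an interior value of the caloric function $q$ is its integral against a smooth kernel, which vanishes to infinite order on the boundary of the part of the cylinder below that point. Substituting $q=\alpha^{-1}\cH p$ and integrating by parts, we bound $q$. The interior estimate for the heat equation then bounds $p$.

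The stochastic integrals $I(t,x)$ in Section~\ref{s3} are treated as follows. On the event under consideration the integrand is bounded by $\kappa^{-C}$, and a bound on its $L^\infty$- or $L^2$-norm makes the quadratic variation at most $V^2$, where $V\ge\kappa^C$. We stop the integrand when these bounds fail. Then all moments of $I(t,x)/V$ are bounded, by the Burkholder--Davis--Gundy inequality. By Kolmogorov's criterion, a H\"older norm of $I$, divided by $\kappa^{-C}$, has bounded moments as well. A union bound over a grid whose mesh is a power of $\kappa$ gives $\sup|I|\le\kappa^{-c}V$ outside an event of probability $\kappa^{1/c}$, for each $c>0$ and small $\eps$.

\section{The linear cocycle}

Since eq.~\eqref{coc} is linear and $\|S^{-1}\|=\|S\|$ in $SL_2(\R)$,
\begin{equation}\label{mom}
\EE\sup_{0\le s,t\le T}\|S_{t,s}\|^q\le e^{C_qT},\qquad T,q\ge1 .
\end{equation}

We use Furstenberg's theorem \cite{Fu} in the following form. Let $g_1,g_2,\dots$ be i.i.d.\ in $SL_2(\R)$, with $\EE\log\|g_1\|<\infty$. Suppose that the closed group generated by the support of $g_1$ is non-compact and preserves no finite set of lines. Then $k^{-1}\log\|g_k\cdots g_1\|$ converges a.s.\ to a positive constant.

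\begin{lemma}\label{lyap}
Let $S_t=S_{t,0}$. There is $c>0$ such that, uniformly in unit vectors $e$, the following holds with probability tending to one as $T\to\infty$:
\[
|S_Te|\ge e^{cT},\qquad\|S_{t,s}\|\le T^4\frac{|S_te|}{|S_se|}\quad(0\le s\le t\le T),
\]
and $\|S_{t,s}\|\le T^{1/10}$ whenever $|t-s|\le1$ and $s,t\le T+1$.
\end{lemma}

\begin{proof}
The last bound follows from \eqref{mom}. The argument $\vartheta$ of $S_te$ solves
\[
d\vartheta=-\sin^2\vartheta\,dt+\cos^2\vartheta\circ dW .
\]
This diffusion on the circle satisfies the parabolic H\"ormander condition. So its transition density at time one is smooth, and hence bounded. For integers $1\le j\le k$, the direction of $S_je$ therefore has a bounded density and is independent of $S_{k,j}$. Thus
\[
\PP\big\{|S_ke|\le T^{-3}\|S_{k,j}\|\,|S_je|\big\}\le CT^{-3}.
\]
A union bound over $j,k\le T+1$, combined with the bound on unit intervals, gives the second inequality.

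The support of $S_1$ contains the matrices $\exp(J\pm J^*)$; see the proof of the next lemma. One of them is hyperbolic, and the other is a rotation by one radian. So Furstenberg's theorem applies, and $|S_Te|\ge T^{-4}\|S_T\|\ge e^{cT}$.
\end{proof}

\begin{lemma}\label{track}
Let $0<\varsigma\le1$ and $dS=(J\,dt+\varsigma J^*dW)S$. For each $c_0>0$ there are $C$ and a neighbourhood $\mathcal U$ of $I$, both independent of $\varsigma$, with the following property. Suppose that $S\bar S^{-1}\in\mathcal U$ at the start of a leg. Then with conditional probability at least $\exp(-C\varsigma^{-2})$ we have $\|S\bar S^{-1}-I\|\le c_0$ during the leg, and $S\bar S^{-1}\in\mathcal U$ at its end.
\end{lemma}

\begin{proof}
Multiplying on the right by a constant matrix, we may assume that $\bar S=I$ at the start. Replace $\varsigma\,dW$ by $(V+V_1(t))\,dt$. After left multiplication by the inverse of the end-point, the derivative of the end-point at $V_1=0$ is
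\[
V_1\mapsto\int V_1\,\bar S^{-1}J^*\bar S\,dt=\int V_1\,\bar\ell^\perp\otimes\bar\ell\,dt .
\]
Here $\bar\ell=(\cos t,\sin t)$ or $(\cosh t,\sinh t)$. The three quadratic monomials in the components of $\bar\ell$ are linearly independent. So this map is onto the traceless matrices, uniformly in the length of the leg.

By the inverse function theorem, an initial error in a small neighbourhood $\mathcal U$ is cancelled by a small control $V_1$, and meanwhile the error stays below $c_0/2$. The solution depends continuously on the path $\varsigma W$ in the uniform norm, because $(I-\varsigma WJ^*)S$ solves an ordinary differential equation. So it suffices that $\varsigma W$ stays within a fixed small distance of $\int(V+V_1)\,dt$. By the Cameron--Martin theorem this has probability at least $\exp(-C\varsigma^{-2})$.
\end{proof}

\end{document}
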